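# A nearly quadratic lower bound for laws of symmetric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial element of length $L$ in a free group lies outside some subgroup of index at most $L^{1/2+o(1)}$. Equivalently, every law of the symmetric group $S_n$ has length at least $n^{2-o(1)}$. The best previous bounds were linear.

## 1. Introduction

For a nontrivial element $w$ of a free group $F$, put
$$D(w)=\min\{[F:H] : H\le F,\ w\notin H\}.$$
Then $w$ is a law of $S_n$ if and only if $D(w)>n$. Let $\alpha(n)$ be the length of the shortest nontrivial two-variable law of $S_n$.

The *divisibility function* $D$ is one of the two basic measures of the residual finiteness of free groups. Its growth is the last problem discussed by Kassabov and Matucci [9]. The following results were known.

* Buskin [6] proved $D(w)\le |w|/2+2$, so $\alpha(n)\ge 2n-O(1)$.
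* Beker, Milićević and Mrazović [1] improved this in 2026 to $D(w)\le \frac25|w|+O(1)$, so $\alpha(n)\ge\frac52n-O(1)$. They note that even the superlinearity of $\alpha(n)$ is open.
* For the special words $uv^{-1}$ with $u,v$ positive, Robson [12] proved $D(w)=O(\sqrt{|w|})$.
* In the other direction, Bou-Rabee and McReynolds [4] showed that $D(w)$ is not $O(\log|w|)$. Kozma and Thom [10] proved $\alpha(n)\le\exp(O(\log^4n\log\log n))$.

We prove superlinearity, and obtain Robson's exponent for all words.

**Theorem.** *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every nontrivial element $w$ of a free group, of any rank, satisfies*
$$D(w)\le C_\varepsilon |w|^{1/2+\varepsilon}.$$
*Consequently $\alpha(n)\ge n^{2-o(1)}$.*

We do not claim that the exponent is optimal. The theorem does not change the bounds for *normal* subgroups, where the worst-case index lies between $|w|^{3/2-o(1)}$ [5] and $O(|w|^3)$ [3].

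**Outline.** We start with a path labelled $w$ and compress it while keeping its ends distinct. A random Schreier graph on about $z$ vertices can carry almost $z$ different subpaths of length $z$ at once. We need only arrange that their continuations separate soon after leaving it. What remains consists of shorter paths, and we repeat at a smaller scale.

Periodic subwords obstruct this, because their continuations need not separate. We wind them around short cycles instead. Winding must not identify branch points, and Section 4 constructs a potential that controls its cost at all later scales.

**Sources of ideas.** We use Stallings graphs [13], as in [6]. Winding a power around a cycle of suitable length is a standard device, used for example in [1]. Locating positions by aperiodic windows goes back to Robson [11]. Edge-by-edge exposure of random permutations is also standard; see [7]. The quadratic scale was suggested by the lower bound for universal traversal sequences in [2]. The only results we import are the Fine–Wilf theorem, Chernoff's inequality and Chebyshev's estimate for primes.

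## 2. Conventions

It suffices to treat $F=F(a,b)$. Indeed, a word of length $L$ involves at most $L$ generators $x_i$. Choose distinct positive words $u_i$ in $a,b$ that end in $b$ and have a common length $O(\log L)$. The substitution $x_i\mapsto u_iau_i^{-1}$ is injective and multiplies lengths by $O(\log L)$.

Fix an integer $h\ge1$. Let $w$ be reduced of length $L$, with $L$ large in terms of $h$. Put
$$k=\sqrt L,\qquad R=\lceil L^{1/(2h)}\rceil,\qquad q_j=R^j\quad(-1\le j\le h).$$
Constants in $O(\cdot)$ depend only on $h$, and $X\lesssim Y$ means $X\le(\log L)^{O(1)}Y$. Note that $k\le q_h=O(k)$. We shall prove
$$D(w)\lesssim R^3k. \tag{1}$$
Since $h$ is arbitrary, this implies the theorem.

A *graph* has directed edges labelled $a$ or $b$, with at most one incoming and one outgoing edge of each label at each vertex. Paths may cross edges backwards, reading the inverse letter. All paths are reduced. A finite graph can be completed to a pair of permutations of its vertices. So it suffices to find a graph with $\lesssim R^3k$ vertices in which $w$ labels a path with distinct ends.

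Let $\mathcal T$ be the Cayley tree of $F$. The universal cover of a connected graph is a subtree of $\mathcal T$, and its deck group is a subgroup of $F$.

Write $\operatorname{per}(c)$ for the least period of the label of a path $c$. It is at most the length of $c$. An *axis* is a bi-infinite path in $\mathcal T$ with periodic label. A path or axis has *class* $j$ if $q_{j-1}<\operatorname{per}\le q_j$.

By the Fine–Wilf theorem [8], a word with periods $d,d'$ and length at least $d+d'$ has period $\gcd(d,d')$. For an integer $q\ge1$ this gives:

* **(P1)** If $\operatorname{per}(c)\le q$, all subpaths of $c$ of length at least $2q$ have the same least period as $c$. Two distinct axes of period at most $q$ share fewer than $2q$ edges.
* **(P2)** If $|c|\ge3q$ and all subpaths of length $3q$ have period at most $q$, then $\operatorname{per}(c)\le q$.

For (P2), apply (P1) to the overlaps of consecutive subpaths of length $3q$.

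## 3. Random blocks

A *block of size $Z$* is the graph of two permutations of $Z$ points, together with two points $o,o'$. A word $c$ is a *passage* of the block if $o\ne o'$ and the path from $o$ labelled $c$ ends at $o'$, with no interior vertex equal to $o$ or $o'$. No passage is a proper prefix or suffix of another.

**Lemma 1.** *There is an absolute constant $C$ with the following property. If $c$ is reduced of length $n\ge1$ and $Z\ge Cn\log(2n)$, then $c$ is a passage of a uniformly random block of size $Z$ with probability at least $1/(2Z)$.*

*Proof.* Let $x_0=o,x_1,\dots,x_n$ be the path labelled $c$. A pair $s<t$ is a *return* if $x_s=x_t$. It is *clean* if at least half of the steps in $[s,t]$ use an edge that is used only once in $[s,t]$.

Fix $s<i\le t$, and condition on $x_s=y$. This is independent of the permutations. Starting from $y$, expose steps $s+1,\dots,i-1$ forwards. Starting again from $y$, expose steps $t,\dots,i+1$ backwards. If $(s,t)$ is a return in which the edge of step $i$ is used only once, then a specified unexposed edge must be present. This has probability at most $1/(Z-n)\le2/Z$. Averaging over $i$ gives
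$$\Pr[(s,t)\text{ is a clean return}]\le4/Z. \tag{2}$$

Call $[s,t]$ *crowded* if it contains at least $(t-s)/8$ clean returns. Let $m$ be the power of two with $m/2<t-s\le m$. Then $[s,t]$ lies in one of $O(n/m)$ intervals $[im,(i+2)m]$. By (2) and Markov's inequality, each of these contains at least $m/16$ clean returns with probability $O(m/Z)$. So a crowded interval exists with probability $O(n\log(2n)/Z)$.

If no interval is crowded, then every return is clean. To see this, let $(s,t)$ be a shortest return that is not clean. Suppose steps $i<i'$ in it use the same edge. If they use it in the same direction, then $(i,i')$ is a shorter return. Otherwise $(i,i'-1)$ is a shorter return, since $c$ is reduced. Thus more than half of the steps are adjacent to an end time of a clean return inside $[s,t]$. Each return accounts for at most four steps, so $[s,t]$ is crowded.

Using (2) again, the probability that $x_0$ or $x_n$ is visited twice is at most $O(n\log(2n)/Z)+8n/Z\le1/2$. Finally, $o'$ is independent and uniform. ∎

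## 4. The cost of winding

### Extensions of trees

For a subtree $T\subseteq\mathcal T$ and $i\ge0$, define $E_i(T)$ as follows. Take every path of $T$ of length $20q_i$ that lies on an axis of class $i$, prolong it along that axis by $20q_i$ edges at each end, and add the result to $T$.

Define $E_i'(T)$ in the same way, using paths of length $10q_i$ and prolonging by $30q_i$. Both operations are monotone in $T$, and $E_i(T)\subseteq E_i'(T)$. Given a starting level $j\le h$, write
$$T_j=T_j'=T,\qquad T_{i-1}=E_i(T_i),\qquad T_{i-1}'=E_i'(T_i').$$

For an axis $A$, let $S(A,T)$ be the set of nearest-point projections to $A$ of the vertices of $T\setminus A$. If $T$ meets $A$, these are the vertices at which $T$ branches off $A$.

**Lemma 2.** *Let $0\le i\le j$.*

*(a) If $\operatorname{per}(A)\le q_i$, every point of $S(A,E_i'(T))$ is within $2q_i$ of $S(A,T)$.*

*If $T$ is finite with at most six leaves, then also:*

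*(b) For any ball of radius $2000q_i$, only $O(1)$ axes of class $i$ contain a path of $T_i'$ of length $10q_i$ lying in that ball.*

*(c) $T_{i-1}'$ meets any ball of radius $1000q_i$ in a tree with $O(1)$ leaves.*

*(d) $|S(A,T_i')|=O(1)$ whenever $\operatorname{per}(A)\le q_i$.*

*Proof.* (a) A new vertex off $A$ lies on an axis $B\ne A$ of class $i$ that shares at least $10q_i$ edges with $T$. By (P1), some vertex of $B\cap T$ is off $A$, and the projection of $B$ to $A$ has diameter less than $2q_i$.

We prove the rest by downward induction on $i$. The tree $T_i'$ meets a ball of radius $2000q_i$ in a tree with $O(1)$ leaves. This is clear for $i=j$, and otherwise follows from (c) for $i+1$. Every path in this intersection therefore lies in one of $O(1)$ paths of length at most $4000q_i$. Now (P1) gives (b).

By (b), applying $E_i'$ adds only $O(1)$ paths inside a ball of radius $1000q_i$. This gives (c).

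Statement (d) is clear for $i=j$. On passing from $T_i'$ to $T_{i-1}'$, all new points of $S$ lie within $2q_i$ of old ones, by (a). By (c), there are $O(1)$ near each old one. ∎

### Cost and potential

Identify the vertices of an axis $A$ of class $i$ with $\mathbb Z$. Consider the positive multiples $P$ of $\operatorname{per}(A)$ for which reduction modulo $P$ is injective on the $10q_i$-neighbourhood of $S(A,T)$ in $A$. Let $\operatorname{cost}(A,T)$ be the least value of $P/q_i$, or $\infty$ if there is no such $P$.

We bound costs as follows. Fix a multiple $Q$ of $\operatorname{per}(A)$ in $(100q_i,101q_i]$. Say that a prime $p$ *confuses* $x,x'\in A$ if
$$|x-x'-tpQ|\le40q_i\quad\text{for some integer }t\ne0.$$
At most one multiple of $Q$ is within $40q_i$ of $x-x'$. Hence:

* **(C1)** Two points at distance at most $L^3$ are confused by $O(\log L)$ primes.
* **(C2)** If $S(A,T)$ lies within $10q_i$ of a set in which $p$ confuses no two points, then $\operatorname{cost}(A,T)\le101p$.

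Let $K=(\log L)^{C_0}$, where $C_0=C_0(h)$ is fixed in the next lemma. For $A$ of class $i$, put
$$e(A,T)=\max\{\operatorname{cost}(A,T)-K,\,0\}$$
if $A\cap T$ has at least $20q_i$ edges, and $e(A,T)=0$ otherwise. For finite $T$ define
$$\Phi_j(T)=\sum_{i=0}^j\ \sum_{A\text{ of class }i}e(A,T_i). \tag{3}$$
Each term is monotone in $T$. We set $\Phi_{-1}=0$.

The next lemma says that, after discarding half of its paths, a tree has nearly linear potential.

**Lemma 3.** *If $C_0$ is large enough, the following hold for all $j\le h$.*

*(a) $\Phi_j(T)=0$ if $T$ has at most six leaves and at most $L^2$ edges.*

*(b) Given $m\le L$ paths in $\mathcal T$ from a common root, each of length at most $L^2$, one can retain at least half of them so that their union $U$ satisfies $\Phi_j(U)\lesssim m$.*

*Proof.* (a) By Lemma 2(d) and (C1), one of the first $O(\log L)$ primes confuses no two points of $S(A,T_i')$. So all costs are $\lesssim1$, and hence at most $K$.

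(b) Orient $\mathcal T$ away from the root. For each given path $v$, put $T_j^v=v$ and $T_{i-1}^v=E_i'(T_i^v)$. Let $\nu_i(x)$ be the number of $v$ with $x\in T_i^v$. Give an edge of $\bigcup_v T_i^v$, from $x$ to its child $y$, the weight
$$\delta_i(xy)=\log\bigl(\nu_i(x)/\nu_i(y)\bigr)\ge0.$$

*Step 1: each $T_i^v$ has total $\delta_i$-weight $\lesssim1$.*

For $i=j$ the sum telescopes and is at most $\log m$. We pass from $i$ to $i-1$, writing $q=q_i$.

Choose a maximal $q$-separated set of vertices of $T_{i-1}^v$. Around one of them take the balls $B'$ and $B$ of radii $2q$ and $50q$. Let $t$ be the vertex of $B$ nearest the root. Let $\eta$ be the $\delta_i$-weight of $T_i^v\cap B$.

If $T_{i-1}^u$ meets $B'$, then $T_i^u$ meets $B$, and so contains $t$. The number of $u$ for which $T_i^u$ contains $t$ but not all of $T_i^v\cap B$ is at most
$$\sum_{xy\subseteq T_i^v\cap B}\bigl(\nu_i(x)-\nu_i(y)\bigr)\le\eta\,\nu_i(t).$$
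If $T_i^u\supseteq T_i^v\cap B$, then $T_{i-1}^u\supseteq T_{i-1}^v\cap B'$, by the definition of $E_i'$. Therefore
$$(1-\eta)\nu_i(t)\le\nu_{i-1}(x)\le\nu_i(t)\qquad(x\in T_{i-1}^v\cap B').$$

So a descending path in $T_{i-1}^v\cap B'$ has $\delta_{i-1}$-weight at most $2\eta$ when $\eta\le1/2$. Its weight is always at most $\log m$. By Lemma 2(c), the whole of $T_{i-1}^v\cap B'$ thus has weight $O(\eta\log L)$.

The balls $B'$ cover the edges of $T_{i-1}^v$. By Lemma 2(c), each vertex lies in $O(1)$ of the balls $B$. The total weight therefore grows by a factor $O(\log L)$, which proves Step 1.

*Step 2: each path has few unpopular exits.*

Let $A$ have class $i\le j$. Let $\tau$ be its vertex nearest the root, and let $\tau^\pm$ be its two vertices at distance $10q_i$ from $\tau$.

An *exit* of $A$ is a vertex $y\notin A$ with $\nu_i(y)>0$ whose parent lies on $A$ beyond $\tau^+$ or $\tau^-$. It is *popular* if $\nu_i(y)\ge\nu_i(\tau^\pm)/2$, with the corresponding sign. A tree $T_i^v$ containing an exit contains the corresponding $\tau^\pm$, and it contains $O(1)$ exits of $A$ by Lemma 2(d). So $A$ has $O(1)$ popular exits.

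Fix $v$, and consider the pairs $(A,y)$ in which $y\in T_i^v$ is an unpopular exit of $A$. For each pair, the path from $\tau^\pm$ to $y$ lies in $T_i^v$ and has weight more than $\log2$. By Lemma 2(b) and (d), each edge lies on $O(1)$ of these paths. By Step 1, there are $\lesssim1$ such pairs for each $v$.

In particular, if $u_A$ is the number of unpopular exits of $A$, then $\sum_Au_A\lesssim m$.

*Step 3: discarding.*

The *base points* of $A$ are $\tau$ and the parents of its popular exits. Among the primes that confuse no two base points, choose $p_A$ uniformly from the first $M(1+u_A)$. Here $M$ is the integer part of a large fixed power of $\log L$. Then $p_A\lesssim1+u_A$.

Call an unpopular exit *bad* if $p_A$ confuses its parent with a base point or with the parent of another exit. By (C1), this has probability $O(M^{-1}\log L)$.

Discard $v$ if one of its pairs from Step 2, for any $i$, has a bad exit. For suitable $M$ this has probability at most $1/2$. Fix an outcome that retains at least half of the paths.

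We claim that $U_i\subseteq\bigcup T_i^v$, where the union is over retained $v$. By induction, it suffices to show that $E_i(\bigcup T_i^v)\subseteq\bigcup E_i'(T_i^v)$. Suppose an axis of class $i$ meets $\bigcup T_i^v$ in a segment of length at least $20q_i$. The vertex $\tau$ divides this segment into two parts, each lying in a single $T_i^v$. A part of length at least $10q_i$ is prolonged by $30q_i$ in both directions under $E_i'$. At least one part is this long. If the other is not, this prolongation covers it and $20q_i$ further edges. This proves the claim.

Consequently each point of $S(A,U_i)$ is either within $10q_i$ of $\tau$, or is the parent of an exit that is not bad. By (C2), $\operatorname{cost}(A,U_i)\le101p_A$.

The choice of $M$ did not depend on $K$, so we may choose $C_0$ to make this at most $K(1+u_A)$. Then $\Phi_j(U)\le K\sum_Au_A\lesssim m$. ∎

### The potential of a graph

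For a finite connected graph, define $\Phi_j$ by (3), taking $T$ to be its universal cover and counting one axis from each orbit of the deck group. For a disconnected graph, add over components.

An *arc* is a path without repeated edges whose interior vertices have degree two. A *$j$-buffer* is an arc $\alpha\beta\gamma$ with
$$|\alpha|,|\gamma|\ge50q_j,\qquad\operatorname{per}(\beta)>q_j.$$
By (P1), an arc of class $j+1$ and length at least $4q_{j+1}$ is a $j$-buffer. A vertex is *$j$-safe* if it divides some arc into two $j$-buffers.

**Lemma 4.** *In a graph with at most $L^2$ edges, take any set of $j$-safe vertices and split each into two leaves. This does not change $\Phi_j$.*

*Proof.* Let $T$ be the universal cover of a component. Let $A$ have class $i\le j$, and let $N$ be its $50q_j$-neighbourhood in $\mathcal T$. Whether a vertex belongs to $E_l(T)$ depends only on the part of $T$ within $40q_l$ of it. Since $1+40(q_0+\dots+q_j)\le50q_j$, we have
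$$e(A,T_i)=e(A,(T\cap N)_i).$$

Cutting $T$ at all lifts of the chosen vertices divides it into pieces. These are the universal covers of components of the split graph, and their stabilizers are the corresponding deck groups.

Suppose the subtree $T\cap N$ contains a cut vertex. It cannot contain a whole buffer, since the middle part $\beta$ would then lie on $A$. So $T\cap N$ lies in a lifted arc. By Lemma 3(a), $A$ contributes zero both for $T$ and for every piece.

Otherwise $T\cap N$ meets at most one piece, and $A$ contributes the same amount for that piece as for $T$. The nonzero terms therefore correspond bijectively, compatibly with the deck group. ∎

## 5. Routing arcs through blocks

A *configuration* is a finite connected graph $G$ with two distinct vertices of degree four joined by a path labelled $w$. Each edge is declared *free* or *frozen*. Frozen edges are never changed again.

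Let $\Lambda$ be the subgraph formed by the free edges. A *port* is a vertex incident with both kinds of edge. A *node* is a vertex of $\Lambda$ that is a port or has degree different from two. From now on all arcs, including buffers, lie in $\Lambda$ and have no interior node. We use two observations.

* **(O1)** If $\Lambda$ has $n$ nodes and is covered by $m$ paths, it can be partitioned into $O(n+m)$ arcs, each a subpath of one of them. Simply cut at the nodes and at the ends of the paths.
* **(O2)** A path in $\Lambda$ that starts at a port and has period at most $q_j$ never reaches a $j$-safe vertex. It would first have to cross a whole buffer.

Fix $j\ge0$ and an integer $\ell\ge1$. A *request* is an arc with vertices numbered $0,\dots,n$, together with vertices $x,y$ and intervals of vertices $I,J$. We require that $\max I<\min J$ and that
$$[0,x],\qquad[x,\min I-\ell],\qquad[\max J+\ell,y],\qquad[y,n]$$
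are $(j-1)$-buffers.

The *left signature* of $s\in I$ is the label of $[s-\ell,s]$. The *right signature* of $t\in J$ is the label of $[t,t+\ell]$. An *option* in a block is a pair $(s,t)\in I\times J$ such that the label of $[s,t]$ is a passage. Distinct options in one block have distinct $s$ and distinct $t$.

**Lemma 5.** *Suppose $\Lambda$ has at most $L^2$ edges. Consider $m\le L$ edge-disjoint requests of length at most $z\le L^2$, each satisfying:*

1. *$|J|\ge z/R$.*
2. *All its signatures have least period greater than $q_{j-1}$.*
3. *In any one block, its options have pairwise distinct left signatures and pairwise distinct right signatures.*
4. *It shares a signature with at most $\mu|I|$ requests.*

*Then $G$ has a label-preserving map onto a new configuration in which a subarc $[s,t]$ of each request is frozen, with $s\in I$ and $t\in J$. Only vertices strictly between $s-\ell$ and $t+\ell$ are identified with others. Moreover:*

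*(a) There are $\lesssim R(1+\mu)$ new ports, $\lesssim Rz(1+\mu)$ new frozen edges and $O(m)$ new nodes.*

*(b) $\Phi_{j-1}(\Lambda)$ increases by $\lesssim m$.*

*(c) The free paths of period at most $q_{j-1}$ starting at an old port are unchanged. Those starting at a new port have length less than $\ell$.*

*Proof.* Take $\lceil R(1+\mu)(\log L)^4\rceil$ independent random blocks of size $Z=\lceil Cz\log(2z)\rceil$. In one block, a request has at most $|I|$ options. By Lemma 1, it has at least $|I||J|/(2Z)$ in expectation. By Chernoff's inequality and a union bound, we can fix the blocks so that every request has more than $2\mu|I|$ options in total.

Choose one option for each request, so that options chosen in the same block have distinct left signatures and distinct right signatures. This can be done greedily, since by conditions 3 and 4 the earlier choices exclude at most $2\mu|I|$ options.

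Group the backward paths from $s$ to $x$ according to the block and the first letter of the passage. Group the forward paths from $t$ to $y$ according to the block and the last letter. Regard each group as a family of paths from a common root in $\mathcal T$.

Apply Lemma 3(b) to the backward groups, and then to what remains of the forward groups. At least $m/4$ requests survive. By monotonicity, the trees formed by their groups have total potential $\Phi_{j-1}\lesssim m$.

For the surviving requests, alter $G$ as follows.

* Delete the interior of $[x,y]$.
* In each block, take the union of the chosen passages, split $o$ and $o'$ into one leaf for each incident edge, and freeze the result.
* Attach the tree of each group by its root to the corresponding leaf.
* Glue the far end of each path in that tree to its vertex $x$ or $y$.

Passages survive the splitting because their interiors avoid $o$ and $o'$. No labels clash at a root, because the requests are reduced. The paths in a group separate within $\ell$ steps, so no labels clash at $x$ or $y$, and these vertices remain $(j-1)$-safe. We obtain a configuration onto which $G$ maps.

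Split the old and new free graphs at all the vertices $x,y$. They then differ only in that some path components have been replaced by the group trees. Lemmas 3(a) and 4 give (b).

Statement (c) follows from (O2) for old ports. For new ports it follows from condition 2, because a free path of length $\ell$ from a root spells a signature or its inverse. Each block supplies at most eight ports and $2Z$ edges, and the trees have $O(m)$ nodes in total. This gives (a).

Repeat with fresh blocks for the remaining requests. After $O(\log L)$ rounds none remain. ∎

## 6. Proof of the theorem

We perform stages $j=h,h-1,\dots,0$. A port created in stage $i$ has *level* $i$. At the start of stage $j$ the following will hold.

* **(H1)** $\Lambda$ has $\lesssim k$ nodes and $\lesssim L$ edges. It is covered by $\lesssim k$ paths of period at most $q_j$.
* **(H2)** $\Phi_j(\Lambda)\lesssim k$.
* **(H3)** A free path of period at most $q_j$ that starts at a port of level $i$ has length at most $4q_i+20\sum_{j<l<i}q_l\le5q_i$.
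* **(H4)** The sum of $q_{\text{level}}$ over all ports is $\lesssim R^2k$. There are $\lesssim R^3k$ frozen edges.

The implied powers of $\log L$ may grow from one stage to the next. This is harmless, as there are only $h+1$ stages.

Initially $G$ is a path labelled $w$ with three pendant edges added at each end, and all edges are free. Since $q_h\ge k$, (H1) holds. Lemma 3(a) gives (H2). There are no ports or frozen edges.

We now describe stage $j$, writing $q=q_j$.

### Step 1: winding periodic paths that avoid the ports

By (O1), partition $\Lambda$ into $\lesssim k$ arcs of period at most $q$. Call an arc *long* if it has class $j$ and length more than $20q$. Its *line* is its maximal continuation in $\Lambda$, in both directions, with the same period. A line is *pinned* if it meets a port.

An unpinned line is the image of $A\cap T$, where $T$ is the universal cover of its component and $A$ is an axis of class $j$. Choose one $A$ from each deck orbit that arises, and put $S_A=S(A,T)$.

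The set $S_A$ is finite by (H2). It is nonempty, since otherwise the component would be a path or cycle without ports, and so would be all of $G$. A nontrivial deck transformation preserves no finite nonempty set of vertices, so none preserves $A$.

It follows that $A\cap T$ is finite. Otherwise two of its vertices, a multiple of the period apart, would have the same image in $\Lambda$, and the deck transformation between them would preserve $A$.

**Prolonging.** Prolong each $A\cap T$ along $A$ by $20q$ edges at both ends, and do the same for all translates. This gives a tree $T^+$ with $T\subseteq T^+\subseteq E_j(T)$.

In the quotient we have attached finite trees, of depth at most $20q$, at vertices that are not ports. So we have a configuration $G^+$. Its free part $\Lambda^+$ has $\lesssim k$ nodes, and monotonicity gives
$$\Phi_{j-1}(\Lambda^+)\le\Phi_j(\Lambda).$$

Suppose $x\in A\cap T^+$ has distance at least $5q$ from $S_A$. By Lemma 2(a), the part of $T^+$ within $2q$ of $x$ lies on $A$. By (P1), no other chosen axis or translate passes through $x$. Since $A$ has trivial stabilizer, the image of $x$ is visited exactly once by all the prolonged lines together.

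**Winding.** Let $N_A$ be the $10q$-neighbourhood of $S_A$ in $A$. It is a finite union of maximal intervals of vertices. By the preceding paragraph, the ends of these intervals give $(j-1)$-safe vertices of $\Lambda^+$. The parts of the prolonged lines outside the sets $N_A$ give disjoint arcs. Delete these arcs, keeping the interval ends.

Put $P_A=q\operatorname{cost}(A,T)$. The set $N_A$ injects into $\mathbb Z/P_A$. Join its intervals, in their cyclic order modulo $P_A$, by new free arcs, so that they form a closed path of length $P_A$ with the periodic label of $A$.

The graph $G^+$ maps to the new graph. The map is the identity on everything retained, and it sends a deleted position $t\in A$ to position $t\bmod P_A$ on the closed path. The two ends of $w$ have degree four, so they are retained. We therefore again have a configuration.

The interval ends are still $(j-1)$-safe. After splitting there, the old and new free graphs differ only by path components. By Lemmas 3(a) and 4, the new free graph has $\Phi_{j-1}\lesssim k$. Winding creates no nodes.

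A free path of period at most $q_{j-1}$ from a port gains at most $20q$ edges in the prolongation. By (O2), winding does not affect it. So (H3) now holds with $j-1$ in place of $j$.

By (H2), and because there are $\lesssim k$ chosen axes,
$$\sum_AP_A\le q\sum_A\bigl(K+e(A,T)\bigr)\lesssim qk\lesssim L.$$
Hence there are still $\lesssim L$ free edges, and the closed paths are covered by $\lesssim k$ paths of length at most $q$. The rest of the free graph is covered by the images of the arcs that were not long and of the long arcs on pinned lines.

### Step 2: routing the pinned periodic paths

Repartition the free graph by (O1), and consider its arcs of class $j$ and length more than $100q$. Each is a subpath of the image of a long arc on a pinned line. By (H3) at the start of the stage, each has length at most $5q_h=O(k)$.

The *type* of such an arc is its bi-infinite periodic label, up to shift and inversion. For a type of period $d$, at most $2d$ maximal paths with that label start at any port. Applying (H3) and (H4) at the start of the stage, we find that
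$$\text{the arcs of one type of period }d\text{ have total length}\lesssim dR^2k. \tag{4}$$

For each power of two $z$, we route the arcs whose length $n$ lies in $(z/2,z]$. Take $\ell=2q$, $x=4q$ and $y=n-4q$. Let $I$ consist of the $d$ vertices starting at $10q$. Let $J$ consist of the $\lceil z/R\rceil$ vertices ending at $n-10q$. These are requests. Condition 1 of Lemma 5 is immediate, and condition 2 follows from (P1).

For condition 3, a signature determines its position modulo $d$, by (P1). So the left signatures are distinct. Suppose two options in one block have the same right signature. Then one of the two passages is a suffix of the other, so they are equal as words. Their starting positions therefore agree modulo $d$. Since $|I|=d$, the options coincide.

Only arcs of the same type can share a signature. By (4), the number of these in the present batch is $\lesssim\min(k,\,dR^2k/z)$. As $|I|=d>q_{j-1}$, condition 4 holds with
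$$\mu\lesssim\min\bigl(k/q_{j-1},\ R^2k/z\bigr).$$
Apply Lemma 5. The sum over ports in (H4) grows by $\lesssim qR(1+k/q_{j-1})\lesssim R^2k$. The number of frozen edges grows by $\lesssim Rz(1+R^2k/z)\lesssim R^3k$.

Each request leaves two free paths of length at most $11q$, together with the arc $[t+2q,n]$, whose length is at most $9q+2n/R$. Repeat the procedure on those remaining arcs that are longer than $100q$. They still satisfy (4). After at most $h+2$ rounds there are none.

Now $\Lambda$ has $\lesssim k$ nodes, and it is covered by $\lesssim k$ paths, each of length at most $q$ or of period at most $q_{j-1}$. If $j=0$, no path has period at most $q_{-1}<1$. In that case there are $\lesssim k$ free edges, and we stop.

### Step 3: routing the aperiodic paths

Let $j\ge1$ and $r=q_{j-1}$. Repartition by (O1), and consider an arc of length at most $q$.

A *barrier* is a subarc of length $3r$ whose least period exceeds $r$. Choose edge-disjoint barriers $\beta_1,\dots,\beta_b$ greedily from left to right. The stretches before, between and after them contain no barrier. By (P2), each stretch is covered by at most three paths of period at most $r$. So is each barrier. If $b<200$, the arc is covered by $O(1)$ such paths, and we leave it alone.

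If $b\ge200$, make the arc a request with $\ell=4r$. Let $x$ be the right end of $\beta_{40}$, and let $I$ be the $r$ vertices starting at the right end of $\beta_{90}$. Define $y$ and $J$ symmetrically, counting barriers from the right. Any arc containing 35 edge-disjoint barriers is a $(j-1)$-buffer, so the four required buffers are present.

Condition 1 of Lemma 5 holds with $z=q$. Each signature contains a barrier, which gives condition 2.

If $s<s'$ in $I$ had equal left signatures, then $[s-4r,s']$ would have period $s'-s<r$. This is impossible, because it contains $\beta_{90}$. The same argument applies on the right, which gives condition 3. Condition 4 holds with $\mu\lesssim k/r$, since there are $\lesssim k$ requests.

Apply Lemma 5. Both quantities in (H4) grow by $\lesssim qR(1+k/r)\lesssim R^2k$. The remaining parts $[0,s]$ and $[t,n]$ of each request are covered by $O(1)$ paths of period at most $r$. This proves (H1) and (H4) for stage $j-1$.

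Conditions (H2) and (H3) for $j-1$ were established in Step 1. Lemma 5(b) and (c) preserve them through Steps 2 and 3, since $\ell\le4q_j$ in both steps. This completes the induction.

### Conclusion

After stage $0$, the configuration has $\lesssim k$ free edges and $\lesssim R^3k$ frozen edges. It is connected, so it has $\lesssim R^3k$ vertices.

Complete it to a pair of permutations. The word $w$ moves one distinguished vertex to the other, so the stabilizer of the first is a subgroup that omits $w$. Its index is
$$\lesssim R^3k=O\bigl(L^{1/2+3/(2h)}\bigr).$$
This proves (1), and taking $h$ large gives $D(w)\le C_\varepsilon L^{1/2+\varepsilon}$.

Finally, if $w$ is a nontrivial law of $S_n$, then $n<D(w)\le C_\varepsilon|w|^{1/2+\varepsilon}$. Hence $\alpha(n)\ge n^{2-o(1)}$. ∎

## References

1. A. Beker, L. Milićević and R. Mrazović, *A note on the shortest law for the symmetric group*, arXiv:2607.08557.
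2. A. Borodin, W. L. Ruzzo and M. Tompa, *Lower bounds on the length of universal traversal sequences*, J. Comput. System Sci. 45 (1992).
3. K. Bou-Rabee, *Quantifying residual finiteness*, J. Algebra 323 (2010).
4. K. Bou-Rabee and D. B. McReynolds, *Asymptotic growth and least common multiples in groups*, Bull. Lond. Math. Soc. 43 (2011).
5. H. Bradford and A. Thom, *Short laws for finite groups and residual finiteness growth*, arXiv:1701.08121.
6. N. V. Buskin, *Economical separability in free groups*, Sib. Math. J. 50 (2009), 603–608.
7. S. Eberhard, *The trivial lower bound for the girth of $S_n$*, arXiv:1706.09972.
8. N. J. Fine and H. S. Wilf, *Uniqueness theorems for periodic functions*, Proc. Amer. Math. Soc. 16 (1965).
9. M. Kassabov and F. Matucci, *Bounding the residual finiteness of free groups*, arXiv:0912.2368.
10. G. Kozma and A. Thom, *Divisibility and laws in finite simple groups*, Math. Ann. 364 (2016), 79–95.
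11. J. M. Robson, *Separating strings with small automata*, Inform. Process. Lett. 30 (1989), 209–214.
12. J. M. Robson, *Separating words with machines and groups*, RAIRO Theor. Inform. Appl. 30 (1996).
13. J. R. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983).
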